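\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cnum}{c_{\rm num}}

\newtheorem{introcon}{Conjecture}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
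\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Numerical Complexity of Fano Type Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14E30, Secondary 14J45, 14M25.}

\begin{abstract}
We introduce the numerical complexity of a generalized log canonical pair $(X,B,\bM)$ for which $N=-(K_X+B+\bM_X)$ is nef. It is obtained from the generalized complexity by subtracting the least total $N$-degree of a basis of $N_1(X)$ formed by rational curves. For $\qq$-factorial $X$ of Fano type and of any dimension, we prove that the numerical complexity is non-negative, and that $(X,\lfloor B\rfloor)$ is toric when it is less than one. For these varieties, this answers a question of Gongyo and Moraga, who asked for a statement containing both their conjecture on generalized complexity and the generalized Mukai conjecture.
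\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A variety whose anticanonical class is very positive has to be very special. There are two classical ways to measure this positivity. One can split $-K_X$ into many divisors, or one can ask $-K_X$ to have large degree on curves. Each way characterizes the projective space, by the theorems of Kobayashi and Ochiai~\cite{KO73} and of Cho, Miyaoka, and Shepherd-Barron~\cite{CMSB02}. In higher Picard rank, they have led to different results.

Counting divisors leads to toric varieties. We write $|B|$ for the sum of the coefficients of a boundary $B$. The next statement was conjectured by Shokurov and proved by Brown, McKernan, Svaldi, and Zong~\cite{BMSZ18}.

\begin{introthm}\label{thm:BMSZ}
Let $(X,B)$ be a $\qq$-factorial projective log canonical pair with $-(K_X+B)$ nef. Then $|B|\leq \dim X+\rho(X)$. If $|B|>\dim X+\rho(X)-1$, then $(X,\lfloor B\rfloor)$ is toric.
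\end{introthm}

Measuring curves leads to the generalized Mukai conjecture~\cite{BCDD03}, which was settled in a recent preprint of OpenAI~\cite{OAI26}.

\begin{introthm}\label{thm:Mukai}
Let $X$ be a smooth Fano variety and let $\iota$ be the least anticanonical degree of a rational curve on $X$. Then $\iota\rho(X)\leq\dim X+\rho(X)$, with equality only for $(\pp^{\iota-1})^{\rho(X)}$.
\end{introthm}

Gongyo and Moraga~\cite{GM23} proposed to count nef divisors along with the boundary. If $\bM=\sum\lambda_j\bM_j$ is a positive combination of nef Cartier divisors on a model of $X$, none of them numerically trivial, we put $|\bM|=\sum\lambda_j$. They stated the following conjecture and proved it for surfaces.

\begin{introcon}\label{conj:GM}
Let $(X,B,\bM)$ be a $\qq$-factorial generalized log Calabi--Yau pair. Then $|B|+|\bM|\leq\dim X+\rho(X)$, and in case of equality $(X,\lfloor B\rfloor)$ is toric.
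\end{introcon}

Their conjecture has a further part on products of projective spaces, for which we refer to~\cite{EFG25,Wat26}. At the end of~\cite{GM23}, they ask whether Conjecture~\ref{conj:GM} can be strengthened so as to contain Theorem~\ref{thm:Mukai}. The difficulty is that a bound on the degrees of curves does not provide any decomposition of $-K_X$ into divisors.

We give such a strengthening and prove it for varieties of Fano type. For a nef divisor $N$ on $X$, we set
\[
\|N\|:=\inf\Big\{\sum_{i=1}^{\rho(X)}N\cdot C_i \ \Big|\ C_1,\dots,C_{\rho(X)}\text{ are rational curves spanning }N_1(X)\Big\}.
\]

\begin{introthm}\label{thm:main}
Let $X$ be a $\qq$-factorial complex projective variety of Fano type. Let $(X,B,\bM)$ be a generalized log canonical pair such that $N:=-(K_X+B+\bM_X)$ is nef. Set
\[
\cnum(X,B,\bM):=\dim X+\rho(X)-|B|-|\bM|-\|N\|.
\]
\begin{enumerate}
\item We have $\cnum(X,B,\bM)\geq0$.
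\item If $\cnum(X,B,\bM)<1$, then $(X,\lfloor B\rfloor)$ is toric.
\end{enumerate}
\end{introthm}

We call $\cnum$ the \emph{numerical complexity}. Both bounds are optimal. Every $\qq$-factorial projective toric variety attains the value $0$ with its toric boundary, and smooth quadrics of dimension at least three attain the value $1$. The case $N=0$ gives Conjecture~\ref{conj:GM} for varieties of Fano type. We do not treat varieties that are not of Fano type. For $\bM=0$, we obtain an inequality in which the left-hand sides of Theorems~\ref{thm:BMSZ} and~\ref{thm:Mukai} are added.

\begin{introcor}\label{cor:sum}
Let $(X,B)$ be a log canonical pair with $X$ as in Theorem~\ref{thm:main} and $-(K_X+B)$ nef. Assume that $-(K_X+B)\cdot C\geq\iota$ for every rational curve $C$. Then
\[
\iota\rho(X)+|B|\leq\dim X+\rho(X).
\]
If the two sides differ by less than one, then $(X,\lfloor B\rfloor)$ is toric.
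\end{introcor}

When there is no boundary, the toric varieties that occur can be identified. This recovers the equality case of Theorem~\ref{thm:Mukai}.

\begin{introcor}\label{cor:product}
Let $X$ be a $\qq$-factorial klt Fano variety. Either $X$ is a product of projective spaces, or $\|-K_X\|\leq\dim X+\rho(X)-1$.
\end{introcor}

The closest earlier result is in~\cite{OAI26}. For a smooth Fano variety with $\iota\geq2$, that paper finds $\rho(X)$ independent classes of genus zero stable maps whose total degree is at most $\dim X+\rho(X)$; see also~\cite{Li26}. This is Theorem~\ref{thm:main}(1) for such varieties with $B=\bM=0$. Its proof uses Gromov--Witten invariants. Relations between Mukai's inequality and complexity were found for spherical varieties in~\cite{GHP25}, and through Cox rings in~\cite{Pea26}. Our proof does not use these results, nor Theorem~\ref{thm:BMSZ}.

As in~\cite{BMSZ18}, we work on the spectrum $Y$ of the Cox ring. We study families of discs in $Y$ that degenerate to an arc through the vertex. Such a degeneration produces rational curves on $X$. They span $N_1(X)$ if the centers of the discs approach the vertex along a general one-parameter subgroup. A dimension count bounds the log discrepancy of the limit arc by $\dim Y$, which gives (1). If $\cnum<1$, then this count is exact. The velocities of the discs then trivialize the tangent sheaf of $Y$ on a finite cover, and (2) follows from this.

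Several ingredients are adapted from other work. We deform curves after a Frobenius twist, following Mori~\cite{Mor79}. The use of many marked points, and of free curves of higher genus in the smooth locus, is close to the work of Jovanovic, Lehmann, and Riedl~\cite{JLRa,JLRb}. Our spaces of discs are analytic versions of the finite-dimensional models of Grinberg, Kazhdan, and Drinfeld~\cite{Dri02}. Their codimensions are related to log discrepancies as in~\cite{EMY03}. The bound by $\dim Y$ is akin to Shokurov's bound for minimal log discrepancies, for which see Landi~\cite{Lan26}.

\section{Preliminaries}\label{sec:prel}

We work over $\cc$. This section fixes the notation and sets up the tools on Cox rings, arcs, and deformations of curves.

\subsection{Numerical complexity}
We refer to~\cite{BZ16,GM23} for generalized pairs. A projective variety $X$ is of \emph{Fano type} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. By the cone theorem, rational curves then span $N_1(X)$, so $\|N\|$ is finite. We call $(X,\lfloor B\rfloor)$ \emph{toric} if $X$ is a toric variety on which $\lfloor B\rfloor$ is invariant.

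Throughout Sections~\ref{sec:prel} and~\ref{sec:main}, the pair $(X,B,\bM)$ is as in Theorem~\ref{thm:main}, and $n=\dim X\geq1$. We write $B=\sum b_kB_k$ with distinct prime divisors $B_k$, and we set
\[
\rho:=\rho(X),\qquad d:=n+\rho,\qquad \kappa:=|B|+|\bM|+\|N\|.
\]
Fix a log resolution $\pi\colon X'\to X$ on which each $\bM_j$ descends to a nef Cartier divisor $M_j\not\equiv0$. Then
\begin{equation}\label{eq:crepant}
-K_{X'}=B'+\textstyle\sum\lambda_jM_j+\pi^*N,
\end{equation}
where $\pi_*B'=B$, and $B'$ has simple normal crossing support and coefficients at most one. Let $X^+\subset X$ be the open set over which $\pi$ is an isomorphism.

\begin{remark}
Suppose that $N\equiv\sum\mu_jN_j$, where $\mu_j\geq0$ and the $N_j\not\equiv0$ are nef Cartier divisors. Each $N_j$ has degree at least one on some member of any basis of curves. Hence $\|N\|\geq\sum\mu_j$, so $\|N\|$ dominates the count of coefficients.
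\end{remark}

\subsection{Cox rings}
We now express the log canonical condition on the Cox ring $R$ of $X$; see~\cite{ADHL15} for the general theory. The ring $R$ is finitely generated~\cite{BCHM10}. The variety $Y:=\Spec R$ is normal of dimension $d$, with Gorenstein canonical singularities~\cite{Bra22}. Let $o\in Y$ be the vertex and let $f_k\in R$ be the equation of $B_k$.

The group $H:=\Spec\cc[\Cl(X)]$ acts on $Y$. The semistable locus $Y^\circ$ of an ample class has a geometric quotient $\varpi\colon Y^\circ\to X$ with finite stabilizers. The set $Y^+:=\varpi^{-1}(X^+)$ is an $H$-torsor over $X^+$. It is smooth, and its complement has codimension at least two in $Y$.

Let $T$ be the identity component of $H$. Its cocharacters form a lattice in $N_1(X)$. We call a cocharacter \emph{positive} if it is positive on all non-zero pseudo-effective classes. This condition defines a non-empty open cone, and a positive cocharacter contracts $Y$ to $o$.

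Choose homogeneous rational functions $g_1,\dots,g_\rho$ on $Y$ with linearly independent degrees. For a non-zero rational $n$-form $\theta$ on $X$, write
\begin{equation}\label{eq:omega}
\varpi^*\theta\wedge d\log g_1\wedge\dots\wedge d\log g_\rho=f_\theta\,\omega,
\end{equation}
where $f_\theta$ is the homogeneous rational function with divisor $\varpi^*\operatorname{div}\theta$. The form $\omega$ generates the canonical sheaf of $Y$. Up to a scalar, it does not depend on $\theta$.

\begin{definition}
Let $G$ be a holomorphic map from a connected manifold to $Y$ whose image meets $Y^+$, and let $E$ be a prime divisor on this manifold. Let $x'\in X'$ be the image of a general point of $E$ under the induced meromorphic map. Given a Cartier divisor $P$ on $X'$, choose $P_0\sim P$ whose support misses $x'$. Let $f$ be the homogeneous rational function with divisor $\varpi^*\pi_*P_0$. We set
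\[
P(E):=\ord_E(f\circ G)\in\zz .
\]
This is independent of the choices and additive in $P$, so it extends linearly to $N^1(X')$. For a divisor $L$ on $X$ we write $L(E):=(\pi^*L)(E)$. We also set
\[
\Phi(E):=\sum b_k\ord_E(f_k\circ G)+\sum\lambda_jM_j(E)+N(E).
\]
If $G$ is a dominant generically finite morphism, we put $a(E):=1+\ord_E(G^*\omega)$.
\end{definition}

We view $H^0(X',P)$ as a subspace of $R$. If $P$ is base point free, then
\begin{equation}\label{eq:min}
P(E)=\min\{\ord_E(h\circ G)\mid h\in H^0(X',P)\}.
\end{equation}

\begin{lemma}\label{lem:positive}
If $G(E)=o$, then $\ord_E(f_k\circ G)\geq1$ and $M_j(E)\geq1$ for all $k$ and $j$.
\end{lemma}

\begin{proof}
The first claim holds because $f_k(o)=0$. Grade $R$ by a positive cocharacter $\xi$, and suppose that it is generated in degrees at most $c$. By~\eqref{eq:min}, we have $P(E)\geq(\pi_*P\cdot\xi)/c$ for very ample $P$, and hence for nef $P$. The class $\pi_*M_j$ is pseudo-effective. It is non-zero, for otherwise the negativity lemma would show that $-M_j$ is numerically effective, and so $M_j\equiv0$. Thus the integer $M_j(E)$ is positive.
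\end{proof}

For ordinary pairs, the next lemma is essentially in~\cite{KO15}.

\begin{lemma}\label{lem:lc}
If $G$ is a dominant generically finite morphism, then $\Phi(E)\leq a(E)$.
\end{lemma}

\begin{proof}
Take local coordinates $z_1,\dots,z_n$ at $x'$ such that $B'$ is supported on $z_1\cdots z_n=0$. Apply~\eqref{eq:omega} to $\theta=dz_1\wedge\dots\wedge dz_n$. Then $\ord_Ef_\theta=K_{X'}(E)$. The form $f_\theta\omega/z_1\cdots z_n$ is a product of logarithmic differentials, so it has at most a simple pole along $E$. Hence
\[
a(E)\geq\textstyle\sum\ord_Ez_i-K_{X'}(E).
\]
Let $D$ be a component of $B'$ with local equation $z_D$ at $x'$. If $\pi_*D=B_k$, then $D(E)=\ord_Ef_k-\ord_Ez_D$. If $D$ is exceptional, then $D(E)=-\ord_Ez_D$. Since the coefficients of $B'$ are at most one, we get $B'(E)\geq\sum b_k\ord_Ef_k-\sum\ord_Ez_i$. The lemma now follows from~\eqref{eq:crepant}.
\end{proof}

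\subsection{Arcs and rational curves}
Here we attach a log discrepancy to an arc in $Y$, and rational curves to a degenerating family of discs.

Fix algebraically independent homogeneous elements $x_1,\dots,x_d\in R$. They define a map $x\colon Y\to\cc^d$, and we write $dx_1\wedge\dots\wedge dx_d=J\omega$. Let $U\subset Y^+$ be the $T$-invariant open set where $J$ and all the $f_k$ are non-zero. Fix a resolution $\widetilde Y\to Y$ which is an isomorphism over $U$, such that $\widetilde Y\setminus U$ is a simple normal crossing divisor $\sum E_i$ and $\widetilde Y\to X'$ is a morphism. As $Y$ is canonical, $a(E_i)\geq1$ for all $i$.

An \emph{arc} is a holomorphic germ $\gamma\colon(\cc,0)\to Y$ with $\gamma(t)\in U$ for $t\neq0$. If its lift to $\widetilde Y$ has contact order $m_i$ with $E_i$, we set $a(\gamma):=\sum m_ia(E_i)$. For any germ of a curve meeting $Y^+$, we write $P(\gamma)$ and $\Phi(\gamma)$ for the values at the divisor $t=0$. For an arc, we have $P(\gamma)=\sum m_iP(E_i)$, and likewise for the order of $f_k$. Therefore, there are positive constants $c_P$ and $c_k$ such that every arc satisfies
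\begin{equation}\label{eq:arcs}
\Phi(\gamma)\leq a(\gamma),\qquad |P(\gamma)|\leq c_P\,a(\gamma),\qquad \ord_t f_k(\gamma)\leq c_k\,a(\gamma).
\end{equation}

\begin{lemma}\label{lem:cycle}
Let $G\colon(\cc^2,0)\to Y$ be a holomorphic germ with $G(s,t)\in Y^+$ for $s\neq0$. Let $D=\{s=0\}$ and $\alpha(s)=G(s,0)$. There are effective integral $1$-cycles $\Gamma$ and $\Gamma'$ on $X'$, with the same support and with rational components, such that:
\begin{enumerate}
\item $P\cdot\Gamma'=P(\alpha)-P(D)$ for every $P$;
\item if $h$ is a general section of a very ample $P$, then $P\cdot\Gamma$ is the number of zeros of $h(G(s,\cdot))$ that tend to $0$ with $s$.
\end{enumerate}
If $\gamma=G(0,\cdot)$ is an arc, then $P(D)=0$ and $P\cdot\Gamma=P(\gamma)$ for every $P$.
\end{lemma}

\begin{proof}
Resolve the induced map to $X'$ by blowing up points over the origin, and let $g$ be the resulting morphism. Summing over the exceptional curves $E$, set
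\[
\Gamma=\sum\ord_E(s)\,g_*E,\qquad\Gamma'=\sum\ord_E(t)\,g_*E.
\]
For $h$ as in (2), we have $\operatorname{div}(h\circ G)=P(D)D+Z$, where $Z$ is the image of $g^*\operatorname{div}h$. The divisor $g^*\operatorname{div}h$ contains no exceptional curve. Near the exceptional locus, it misses the strict transforms of the axes. By the projection formula, $Z\cdot\{s=0\}=P\cdot\Gamma$ and $Z\cdot\{t=0\}=P\cdot\Gamma'$. Together with~\eqref{eq:min}, this gives all the claims for very ample $P$. The general case follows by linearity.
\end{proof}

\subsection{Deformations of curves with boundary}\label{subsec:def}
In this subsection, we build finite-dimensional spaces of maps to $Y$ and estimate their dimension from both sides.

Let $S$ be one of the following surfaces:
\begin{itemize}
\item the plane $\cc^2$ with coordinates $(s,z)$;
\item a cone $\Spec\bigoplus_jH^0(C,L^j)$, where $L$ is ample on a smooth projective curve $C$. In this case $s\in H^0(C,L)$ is a section with simple zeros, and $z$ is a homogeneous function such that $s=z=0$ only at the vertex $0$.
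\end{itemize}
In both cases, $\cO(S)$ is a finite free module over $\cc[s,z]$. The curve $s=0$ is a reduced union of lines through $0$, which we call \emph{branches}. Let $\delta$ be the colength of its structure sheaf in that of its normalization.

Let $F\colon(S,0)\to Y$ be a holomorphic germ which restricts to an arc on each branch. Fix a small $\epsilon>0$. For small $s$, let $C_s$ be the part of the fiber of $S$ over $s$ where $|z|\leq\epsilon$. Let $\cP\subset\cO(S)^d$ be the space of tuples of polynomials of degree less than $m$ in fixed generators of $\cO(S)$.

The map $x$ is \'etale along $F(\partial C_0)$. So for small $(s,p)\in\cc\times\cP$, the map $x\circ F+p$ has a unique lift to $Y$ near $\partial C_s$ which is close to $F$. Let $\cZ$ be the set of $(s,p)$ for which this lift extends to a holomorphic map $\varphi\colon C_s\to Y$. We identify $(s,p)$ with $\varphi$. We call $\varphi$ \emph{good} if $s\neq0$ and $\varphi(C_s)\subset Y^+$.

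The set $\cZ$ is analytic. Indeed, embed $Y$ in an affine space and expand the coordinates of the lift in a basis of $\cO(S)$ over $\cc[s,z]$. The coefficients are Laurent series in $z$ that depend holomorphically on $(s,p)$, and $\cZ$ is defined by the vanishing of their negative parts. This also shows that the universal map is holomorphic. By the proper mapping theorem, the maps that are not good form an analytic subset of $\cZ$.

Let $\ell$ be the number of zeros of $J\circ\varphi$ on the normalization of $C_s$. It is a winding number along $\partial C_s$, so it depends only on $F$.

\begin{lemma}\label{lem:lower}
Near a good point, $\cZ$ is defined in $\cc\times\cP$ by $\ell$ equations.
\end{lemma}

\begin{proof}
Away from the zeros of $J\circ\varphi$, a small deformation of $x\circ\varphi$ lifts uniquely. Take a small closed disc around a zero of order $\ell'$, which $\varphi$ maps into a chart of $Y^+$. Consider the Banach space of continuous maps from this disc to $\cc^d$ that are holomorphic in the interior. The differential of $\varphi'\mapsto x\circ\varphi'$ at $\varphi$ is multiplication by a matrix whose determinant has exactly $\ell'$ zeros, none of them on the boundary. It is injective, with closed image of codimension $\ell'$. Hence the maps admitting a lift close to $\varphi$ form a submanifold of codimension $\ell'$. These lifts glue to the outer one by uniqueness. Summing over the zeros gives $\ell$ equations.
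\end{proof}

\begin{lemma}\label{lem:upper}
Let $W\subset\cZ$ be a locally closed submanifold of codimension $c$ in $\{s\}\times\cP$, where $s=0$ unless $S=\cc^2$. Assume that $m>c+\ell$. For $\varphi\in W$, let $\gamma_b$ be the arcs given by the branches of $C_s$ at $z=0$. Let $k_b$ be the least order along $\gamma_b$ of a function $\omega(v_1,\dots,v_d)$, where the $v_i$ are derivatives of $\varphi$ in directions tangent to $W$. Then some $\varphi\in W$ satisfies
\[
\sum_ba(\gamma_b)\leq\sum_bk_b\leq c-\ell+d\delta.
\]
\end{lemma}

\begin{proof}
We work on the normalization of $C_s$. After shrinking $W$, we may assume that the lifts $\tilde\varphi$ to $\widetilde Y$ and the points that they send to $\sum E_i$ vary holomorphically, with constant contact orders. Fix $\varphi\in W$ and put $\mathcal E=\tilde\varphi^*T_{\widetilde Y}(-\log\sum E_i)$. Let $\gamma$ be the arc given by $\varphi$ at any point. The value of $\omega$ on a local basis of $\mathcal E$ has order $a(\gamma)$ at this point.

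The origin of $\gamma_b$ does not move. Hence every derivative $v$ is a section of $\mathcal E$ there, and $a(\gamma_b)\leq k_b$. Let $\Lambda_b\subset\cc\{t\}^d$ be the module generated by the germs of the $dx(v)$ along $\gamma_b$. Its colength is $\ord J(\gamma_b)+k_b$. If $k_b=\infty$, we enlarge $\Lambda_b$ to a module of finite but arbitrarily large colength, and the estimate below excludes this case.

Let $\zeta_1,\dots,\zeta_\nu$ be the other zeros of $J\circ\varphi$, so $\nu\leq\ell$. The module $\Lambda_{\zeta_i}:=dx(\mathcal E_{\zeta_i})$ has colength at least $\ord_{\zeta_i}(J\circ\varphi)+1$, because all $a(E_i)\geq1$. So the direct sum $\mathcal Q$ of all the modules $\cc\{t\}^d/\Lambda$ has dimension at least $\ell+\nu+\sum k_b$.

If $v$ is the derivative in the direction $p\in\cP$, then $dx(v)=p$. The directions tangent to $W$ that fix every $\zeta_i$ to first order form a subspace of $\cP$ of codimension at most $c+\nu$. This subspace maps to zero in $\mathcal Q$. Thus the image of $\cP$ in $\mathcal Q$ has dimension at most $c+\nu<m$.

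The images of the polynomials of degree less than $j$ increase strictly with $j$ until they stabilize. So the image of $\cP$ equals that of $\cO(S)^d$, which has codimension at most $d\delta$ in $\mathcal Q$. We obtain $\ell+\nu+\sum k_b-d\delta\leq c+\nu$.
\end{proof}

If $S=\cc^2$, the lemma also holds for a submanifold of codimension $c$ in $\cc\times\cP$, as we see by passing to a general fiber of $s$. In each application, $c$ is bounded independently of $m$, and we take $m$ large without further comment.

\section{Numerical complexity and toric pairs}\label{sec:main}

This section is devoted to Theorem~\ref{thm:main}, which we restate as follows.

\begin{theorem}\label{thm:kappa}
If $\kappa>d-1$, then $\kappa\leq d$ and $(X,\lfloor B\rfloor)$ is toric.
\end{theorem}

The proof has four parts. In Subsection~\ref{subsec:wedge}, we construct a family of discs degenerating to the vertex of $Y$. In Subsection~\ref{subsec:ineq}, we deform it and prove the inequality. In Subsection~\ref{subsec:quot}, we show that $Y$ is a finite quotient of an affine space. In Subsection~\ref{subsec:toric}, we show that the group involved is abelian.

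We assume $\kappa>d-1$ from now on, and make the following choices. Fix $\epsilon_0\in(0,1)$ with $(1-\epsilon_0)\kappa>d-1$, and a very ample divisor $Q$ on $X'$. Call a curve on $X'$ \emph{short} if its $Q$-degree is at most $c_Qd/\epsilon_0$. Short curves have finitely many classes. So we can fix a primitive positive cocharacter $\beta$ which lies in no proper subspace of $N_1(X)$ spanned by images of short curves.

\begin{definition}
A \emph{wedge} is a holomorphic germ $F\colon(\cc^2,0)\to(Y,o)$ such that:
\begin{itemize}
\item $F(s,t)\in Y^+$ for $s\neq0$;
\item $F(0,\cdot)$ is an arc, called the \emph{special arc};
\item $F(s,0)=\beta(s^e)y(s)$, where $e\geq1$ and $y$ is a holomorphic germ with $y(0)\in Y^+$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:wedge}
If the special arc $\gamma$ of a wedge satisfies $a(\gamma)\leq d$, then $\kappa\leq a(\gamma)=d$.
\end{lemma}

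\begin{proof}
Apply Lemma~\ref{lem:cycle}. We have $Q\cdot\Gamma=Q(\gamma)\leq c_Qd$, so the components of $\Gamma$ are short. We also have $\pi_*\Gamma'\equiv e\beta$. By the choice of $\beta$, the images of these components span $N_1(X)$. Hence $N(\gamma)=N\cdot\pi_*\Gamma\geq\|N\|$. By Lemma~\ref{lem:positive} and~\eqref{eq:arcs}, we get $\kappa\leq\Phi(\gamma)\leq a(\gamma)$. Finally, $a(\gamma)$ is an integer and $\kappa>d-1$.
\end{proof}

\subsection{Existence of wedges}\label{subsec:wedge}
We first map a fixed cone to $Y$ with arbitrarily large weight. We then deform this map until a marked point leaves the vertex of the cone.

\begin{lemma}\label{lem:cone}
There is a cone $S$ as in Subsection~\ref{subsec:def} with the following property. For infinitely many integers $q>0$, there is a morphism $F_q\colon S\to Y$ which sends $S\setminus\{0\}$ to $Y^+$, restricts to an arc on each branch, and satisfies $F_q(\lambda\cdot\sigma)=\beta(\lambda^q)F_q(\sigma)$.
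\end{lemma}

\begin{proof}
The group $\beta(\cc^*)$ acts freely on $Y^+$ and $Y$ is klt. Hence $Y_\beta:=(Y\setminus\{o\})/\beta(\cc^*)$ is a klt Fano variety~\cite{Kol04}.

We claim that every non-zero torsion-free quotient $\mathcal F$ of its tangent sheaf has positive degree. By~\cite[Theorem 1.4]{Ou23}, on a $\qq$-factorial log canonical projective variety with nef anticanonical class, such a quotient has pseudo-effective determinant. We apply this on a small $\qq$-factorialization of $Y_\beta$, where pseudo-effective divisors are $\qq$-effective. If $\mathcal F$ has non-positive degree, it follows that $\det\mathcal F$ is torsion. The associated cyclic quasi-\'etale cover is a klt Fano variety with a non-zero reflexive form of positive degree. This is impossible, since it is rationally connected~\cite{Zha06} and so has no such forms~\cite[Theorem 5.1]{GKKP11}.

Let $C\subset Y^+/\beta(\cc^*)$ be a general complete intersection curve of high degree, and let $L$ be the restriction of $\cO(1)$ to $C$. By~\cite{MR82}, all quotient bundles of $T_{Y_\beta}|_C$ have positive degree. The bundle $T_{Y^+}$ descends to an extension
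\[
0\to\cO_C\to\cA\to T_{Y_\beta}|_C\to0.
\]
It does not split, because its pull-back to $T_C$ is the Atiyah sequence of $L$. A quotient bundle of $\cA$ of non-positive degree would be the isomorphic image of $\cO_C$, giving a splitting. So $\cA$ is ample by~\cite{Har71}. Replace $C$ with the cyclic cover defined by a general section of a high power of $L$. Then $L$ has a section $s$ whose zeros are simple and lie under $U$, and $\cA$ is still ample. This gives $S$ and $F_1$.

Equivariant maps $S\setminus\{0\}\to Y^+$ of weight $q$ are the sections of a smooth fibration over $C$ with fiber $Y^+$. Spread out all the data over a finitely generated subring of $\cc$. Choose a closed point of its spectrum at which $\cA$ remains ample, and let $q$ be a power of the order of the residue field. Over this point, the composition of $F_1$ with the $q$-th power Frobenius $\mathrm{Fr}$ of $S$ has weight $q$. The corresponding section has normal bundle $\mathrm{Fr}^*\cA$.

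As $\cA$ is ample, the minimal slope of $\mathrm{Fr}^*\cA$ tends to infinity with $q$. Hence $H^1(C,\mathrm{Fr}^*\cA)=0$ for large $q$. The scheme of sections is then smooth over the base at this section~\cite[Chapter II.1]{Kol96}. So its open subset of sections sending the zeros of $s$ into $U$ has a complex point. This point gives $F_q$, which extends over the vertex by normality.
\end{proof}

\begin{proposition}\label{prop:wedge}
There exists a wedge.
\end{proposition}

\begin{proof}
Take $S$ from Lemma~\ref{lem:cone}. Choose an integer $r\geq1+d\delta$ with
\begin{equation}\label{eq:r}
(1-\epsilon_0)\kappa r>(d-1)r+1+d\delta.
\end{equation}
Let $\vartheta(s,z)$ be a homogeneous equation of the branch locus of $(s,z)\colon S\to\cc^2$. For points $\sigma_1,\dots,\sigma_r\in C_s$, put $z_i=z(\sigma_i)$ and
\[
\Theta(\sigma)=\prod_i\vartheta(s,z_i)\prod_{i<j}(z_i-z_j).
\]
Let $c-1$ be the degree of $\Theta$ for the grading of $S$. Choose general points $\sigma_i^0\in S$ with $s(\sigma^0_i)=1$. Finally, take $F=F_q$ with $q$ very large, and set $y_i=F(\sigma_i^0)\in Y^+$. Below, the constants implied by $O(\cdot)$ depend only on the choices made before $q$.\\

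\noindent\textit{Step 1:} We deform $F$ together with $r$ marked points.

Consider the analytic set of tuples $(\varphi,\sigma_1,\dots,\sigma_r,u)$, with $\varphi=(s,p)\in\cZ$, $\sigma_i\in C_s$, and $u\in\cc$, such that
\[
\varphi(\sigma_i)=\beta(s^q)y_i\quad\text{for all }i,\qquad u\,\Theta(\sigma)=s^c.
\]
It contains the curve given by $p=0$, $\sigma_i=s\cdot\sigma_i^0$, and $u=s/\Theta(\sigma^0)$. Let $\cZ'$ be an irreducible component containing this curve. At a point of the curve with $s\neq0$, the map $\varphi$ is good, each marked point adds one parameter and $d$ equations, and $u$ is determined. By Lemma~\ref{lem:lower}, the non-empty set $\cZ'_0:=\cZ'\cap\{s=0\}$ has
\[
\dim\cZ'_0\geq\dim\cP-\ell-(d-1)r.
\]

Through any point of $\cZ_0'$ there is a germ of a curve in $\cZ'$ whose other points are good. Parametrize it by $\lambda$, with $s=\lambda^e$. We get a map $F'$ from the base change $S'$ of the family $(C_s)$ to $Y$, and sections $\sigma_i(\lambda)$ with $F'(\sigma_i(\lambda))=\beta(\lambda^{eq})y_i$. If $\sigma_i(0)\neq0$ for some $i$, then the family is smooth at $\sigma_i(0)$, and the germ of $F'$ at this point is a wedge.

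So we may assume that all the $\sigma_i$ equal $0$ on $\cZ_0'$, and we look for a contradiction. The fibers of $\cZ'_0\to\cP$ then have dimension at most one. By Lemma~\ref{lem:upper}, there is a point of $\cZ'_0$ at which
\begin{equation}\label{eq:cheap}
\sum_ba(\gamma_b)\leq(d-1)r+1+d\delta\leq dr.
\end{equation}
We take $F'$ as above through this point.\\

\noindent\textit{Step 2:} We attach cycles of rational curves to each marked point.

Since $u$ is holomorphic, every factor of $\Theta(\sigma(\lambda))$ has order at most $ec$ in $\lambda$. Thus, for small $\lambda\neq0$, the discs $z=z_i(\lambda)+\lambda^{ec}t$, with $|t|$ less than a small constant, are disjoint and avoid the branch locus. They lift to disjoint discs in $S'$ centered at the $\sigma_i(\lambda)$. The lifts are bounded, so they extend across $\lambda=0$. Composing with $F'$ gives germs $G_i(\lambda,t)$. Let $D_i$, $\alpha_i$, $\Gamma_i$, and $\Gamma_i'$ be attached to $G_i$ by Lemma~\ref{lem:cycle}.

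Let $h\in R$ be such that $k(h):=\sum_b\ord h(\gamma_b)$ is finite. The norm of $h\circ F'$ to the $(\lambda,z)$-plane is a unit times a Weierstrass polynomial of degree $k(h)$ in $z$. So exactly $k(h)$ zeros of $h\circ F'$ on the nearby fibers tend to the vertex. Since the discs are disjoint, we get
\begin{equation}\label{eq:total}
\sum_iP\cdot\Gamma_i\leq\sum_bP(\gamma_b)
\end{equation}
for very ample $P$, and hence for nef $P$.

Substitute $z=z_i(\lambda)+\lambda^{ec}t$ in the Weierstrass polynomial. The leading coefficient in $t$ becomes $\lambda^{eck(h)}$. As $h\circ F'$ divides its norm, we have
\begin{equation}\label{eq:depth}
\ord_{D_i}(h\circ G_i)\leq ec\,k(h).
\end{equation}
By~\eqref{eq:arcs} and~\eqref{eq:cheap}, we have $k(h)=O(1)$ if $h$ is some $f_k$, or a general section of a fixed very ample divisor. Hence $P(D_i)/e=O(1)$ for each fixed $P$. On the other hand, $P(\alpha_i)=eq\,(\pi_*P\cdot\beta)$. Lemma~\ref{lem:cycle} gives
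\begin{equation}\label{eq:direction}
\frac{P\cdot\Gamma_i'}{eq}=\pi_*P\cdot\beta+O(1/q).
\end{equation}

\noindent\textit{Step 3:} We show that most marked points contribute at least $\kappa$ to $\sum_b\Phi(\gamma_b)$.

For large $q$, \eqref{eq:direction} gives $M_j\cdot\Gamma_i'>0$. As $M_j$ is nef and Cartier, $M_j\cdot\Gamma_i\geq1$. So $\sum_bM_j(\gamma_b)\geq r$ by~\eqref{eq:total}.

The function $f_k\circ G_i$ has order $eq\,(B_k\cdot\beta)$ on $t=0$. For large $q$, this exceeds its order along $D_i$, by~\eqref{eq:depth}. So $f_k\circ F'$ has a zero in each of the $r$ discs, and $\sum_b\ord f_k(\gamma_b)\geq r$.

Next, $\sum_iQ\cdot\Gamma_i\leq c_Qdr$ by~\eqref{eq:arcs}, \eqref{eq:cheap}, and~\eqref{eq:total}. Hence, for at least $(1-\epsilon_0)r$ indices $i$, all the components of $\Gamma_i$ are short. By~\eqref{eq:direction}, the span of their images in $N_1(X)$ is within distance $O(1/q)$ of $\beta$. Only finitely many spans are possible, and no proper one contains $\beta$. So for large $q$ the span is $N_1(X)$, and $N\cdot\pi_*\Gamma_i\geq\|N\|$ for these indices.

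Adding up and using~\eqref{eq:total} for $\pi^*N$, we find
\[
\sum_ba(\gamma_b)\geq\sum_b\Phi(\gamma_b)\geq(1-\epsilon_0)\kappa r.
\]
This contradicts~\eqref{eq:r} and~\eqref{eq:cheap}.
\end{proof}

\subsection{The inequality}\label{subsec:ineq}
We now apply Subsection~\ref{subsec:def} to a wedge $F$, with $S=\cc^2$ and $z=t$. The points of $\cZ$ are discs in $Y$, and $\delta=0$. Let $\ev\colon\cZ\to Y$ be the map $\varphi\mapsto\varphi(0)$.

\begin{proposition}\label{prop:finite}
We have $\kappa\leq d$. Moreover, there are an irreducible germ $\cT_1\subset\cZ$ whose general point is good, a smooth germ $W$ of dimension $1+\dim\cP-\ell-d$, and a map $\pr\colon\cT_1\to W$, such that
\[
(\pr,\ev)\colon\cT_1\to W\times(Y,o)
\]
is finite and surjective.
\end{proposition}

\begin{proof}
Let $\cT$ be an irreducible component of $\cZ$ containing the curve $p=0$. By Lemma~\ref{lem:lower}, it has codimension at most $\ell$ in $\cc\times\cP$. Let $\cG\subset\cT\times\cc\times Y$ be the closure of
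\[
\{(\varphi,\lambda,y)\mid\lambda\neq0,\ \varphi(0)=\beta(\lambda)y\}\simeq\cT\times\cc^*.
\]
This is an analytic set. We view $\cG_0:=\cG\cap\{\lambda=0\}$ as a subset of $\cT\times Y$. It has pure dimension $\dim\cT$.

The wedge $F$ gives a point $(\varphi,y)\in\cG_0$ with $y\in Y^+$. Conversely, take any such point. It lies on a germ of a curve in $\cG$ whose other points are good and have $\lambda\neq0$. So $\varphi$ is the special arc of a wedge.

Let $\mathcal D$ be a component of $\cG_0$ that meets $\cT\times Y^+$. A neighborhood of a general point of $\mathcal D$ projects onto a submanifold $W_{\mathcal D}$ of dimension at least $\dim\cT-d$. Its codimension $c$ in $\cc\times\cP$ is at most $\ell+d$. By Lemma~\ref{lem:upper}, some $\varphi\in W_{\mathcal D}$ has $a(\varphi)\leq c-\ell\leq d$. By Lemma~\ref{lem:wedge}, we conclude that $\kappa\leq d$ and $c=\ell+d$.

In particular, $\dim W_{\mathcal D}=\dim\cT-d$, so $\mathcal D$ contains an open subset of $W_{\mathcal D}\times Y$. As $Y$ is irreducible, $\mathcal D$ lies in $W^*\times Y$, where $W^*$ is the analytic set of all $\varphi$ with $\{\varphi\}\times Y\subset\cG_0$. Let $W$ be the germ of $W^*$ at a smooth point $\gamma$ where it has dimension $\dim\cT-d$. Near $(\gamma,o)$, every component of $\cG_0$ other than $W\times Y$ lies over $Y\setminus Y^+$. Hence it meets $W\times Y$ in dimension at most $\dim\cT-2$.

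Let $\cG_1$ be a local irreducible component of $\cG$ at $(\gamma,0,o)$ that contains $W\times\{0\}\times Y$. We use Grothendieck's connectedness theorem~\cite[XIII, Th\'eor\`eme 2.1]{SGA2}. It says that the zero set of a function on an irreducible germ of dimension $k$ cannot be disconnected by removing a subset of dimension less than $k-2$. Here $k=\dim\cT+1$. Therefore
\[
\cG_1\cap\{\lambda=0\}=W\times\{0\}\times Y.
\]

Let $\pr$ be a local holomorphic retraction of $\cc\times\cP$ onto $W$. The point $(\gamma,0,o)$ is isolated in its fiber of the map $(\pr,\lambda,y)\colon\cG_1\to W\times\cc\times Y$. So this map of germs is finite, and it is surjective by dimension. Choose a point $(\varphi_1,\lambda_1,o)\in\cG_1$ over $(\gamma,\lambda_1,o)$, with $\lambda_1\neq0$ small. A local component of $\cG_1$ at this point has the form $\cT_1\times(\cc,\lambda_1)$, where $\cT_1$ is a local component of $\cT$ at $\varphi_1$. This $\cT_1$ has the required properties.
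\end{proof}

\subsection{Reduction to quotient singularities}\label{subsec:quot}
Each $w\in W$ determines finitely many discs through every point of $Y$ near $o$. Their velocities form a multivalued vector field. We show that $d$ of these fields give a frame.

\begin{proposition}\label{prop:quot}
There is a finite morphism $V\to Y$, \'etale over $Y^+$, with $V\simeq\cc^d$.
\end{proposition}

\begin{proof}
\textit{Step 1:} We compute a determinant along a curve through $o$.

Outside a proper analytic subset of $W\times Y$, the map $(\pr,\ev)$ is a covering and all the discs are good. Take an arc $\alpha(s)$ with $\alpha(0)=o$ such that $W\times\alpha$ is not contained in this subset. Replace $W$ with a small ball around a general point. Then $(w,\alpha(s))$ avoids the subset for all small $s\neq0$. After replacing $s$ with a power of itself, we can lift $(w,\alpha(s))$ to a holomorphic family $\varphi_{w,s}$ in $\cT_1$. The lift extends across $s=0$ because it is bounded.

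The discs $\varphi_{w,0}$ form a submanifold of codimension $\ell+d$ in $\cc\times\cP$. By Lemma~\ref{lem:upper}, there are a point $w\in W$ and constant vector fields $\partial_1,\dots,\partial_d$ on $W$ such that
\[
\Omega(s,t):=\omega\big(\partial_1\varphi_{w,s}(t),\dots,\partial_d\varphi_{w,s}(t)\big)
\]
has order at most $d$ in $t$ on $s=0$. The function $\Omega$ is holomorphic on a punctured neighborhood of the origin, and hence at the origin. Each $\partial_i\varphi_{w,s}$ vanishes at $t=0$, because $\varphi_{w,s}(0)=\alpha(s)$. So $\Omega/t^d$ is holomorphic, and it is a unit.

Let $\eta(w,s)$ be the velocity of $\varphi_{w,s}$ at $t=0$. Setting $t=0$ in $\Omega/t^d$, we see that $\omega(\partial_1\eta,\dots,\partial_d\eta)$ has a non-zero limit as $s\to0$. This function is a mixed derivative, at $(w,\dots,w)$, of
\[
\Delta(w_1,\dots,w_d,s):=\omega\big(\eta(w_1,s),\dots,\eta(w_d,s)\big).
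\]
Hence we can fix $w_1,\dots,w_d\in W$ for which the Laurent series of $\Delta$ in $s$ has a non-zero constant term.\\

\noindent\textit{Step 2:} We trivialize the tangent bundle on a finite cover.

Form the fiber product over $Y$ of the spaces $\pr^{-1}(w_i)$. It is finite over $Y$, and it is \'etale along the curve $(\varphi_{w_i,s})_i$ for $s\neq0$. Take the local component containing this curve. Let $Z\to(Y,o)$ be its normalized Galois closure, with group $K$, and let $Z^+$ be the preimage of $Y^+$.

The velocities of the $d$ discs define sections $\eta_1,\dots,\eta_d$ of the pull-back of $T_{Y^+}$ to $Z^+$. The complement of $Z^+$ has codimension at least two, so $\omega(\eta_1,\dots,\eta_d)$ extends to a holomorphic function on $Z$. On a lift of the curve, it restricts to $\Delta$. By Step 1, it is a unit. Thus the sections of the pull-back of $T_{Y^+}$ form a free $\cO_Z$-module $\mathcal E$, which generates every fiber over $Z^+$.\\

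\noindent\textit{Step 3:} We remove the ramification.

Let $\mathfrak m$ be the maximal ideal of $\cO_Z$. By averaging, the map $\mathcal E\to\mathcal E/\mathfrak m\mathcal E$ has a $K$-equivariant linear section. Its image $\mathcal E_0$ maps isomorphically onto every fiber over $Z^+$. Let $K_0$ be the kernel of the action of $K$ on $\mathcal E_0$.

An element of $K$ that fixes a point of $Z^+$ acts trivially on the fiber there, because the bundle comes from $Y^+$. So it lies in $K_0$. Hence $Z^+/K_0\to Y^+$ is \'etale, and a basis of $\mathcal E_0$ descends to a frame of the tangent bundle of $Z^+/K_0$.

Since $\beta$ contracts $Y$ to $o$, this local covering extends to a finite \'etale covering of $Y^+$. Let $V$ be the normalization of $Y$ in it. Then $V$ is klt and has a single point over $o$, where its tangent sheaf is free. A klt variety with locally free tangent sheaf is smooth~\cite[Theorem 6.1]{GKKP11}, so $V$ is smooth at this point. A multiple of $\beta$ lifts to $V$ and gives a positive grading with this point as the vertex. Therefore $\cO(V)$ is a polynomial ring.
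\end{proof}

\subsection{Quotient case}\label{subsec:toric}
We finish the proof by studying monomial valuations on $V$.

The preimage of $Y^+$ in $V$ is simply connected, so every element of $H$ lifts to $V$. The lifts form an algebraic group $\widehat H$, which is an extension of $H$ by a finite group. Its identity component $\widehat T$ is a torus. This torus is central, since it is connected and all commutators lie in the finite kernel. The group $\widehat H$ is reductive and preserves the grading of $\cO(V)$, so we may assume that it acts linearly. It preserves the weight spaces $V_\chi$ of $\widehat T$.

Let $V^\circ$ be the preimage of $Y^\circ$. Then $X=V^\circ/\widehat H$, and $\widehat X:=V^\circ/\widehat T$ is finite over $X$. We only use linear coordinates that are eigenvectors of $\widehat T$. In such coordinates, $V\setminus V^\circ$ is a union of coordinate subspaces of codimension at least two.

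Let $u$ be a monomial valuation with positive rational weights $u_1,\dots,u_d$. It is a multiple of a divisorial valuation, so $P(u)$ and $\Phi(u)$ are defined by homogeneity. Lemma~\ref{lem:lc} reads
\begin{equation}\label{eq:monomial}
\Phi(u)\leq u_1+\dots+u_d.
\end{equation}
Let $u(\chi)$ be the least weight of a coordinate of $V_\chi$.

Given $h\in\widehat H$ of finite order, choose coordinates in which $h$ is diagonal, with eigenvalues $e^{2\pi\sqrt{-1}a_i}$ and $0<a_i\leq1$. Let $u^h$ be the valuation with weights $a_i$. We use the same coordinates for $h^{-1}$. The average $\bar u^h$ of the weights of $u^h$ and $u^{h^{-1}}$ equals $1/2$ on the coordinates moved by $h$, and $1$ on the others.

\begin{lemma}\label{lem:monomial}
The following statements hold.
\begin{enumerate}
\item In fixed coordinates, $u(f_k)$ and $M_j(u)$ are concave functions of the weights.
\item The number $N(u)$ is a concave non-decreasing function of the numbers $u(\chi)$. This function does not depend on the coordinates.
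\item If $h\in\widehat H$ fixes a point of $V^\circ$, then $N(u^h)\geq\|N\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:min}, $P(u)$ is a minimum of linear functions when $P$ is very ample. The same is true for $u(f_k)$. Passing to limits gives (1).

Let $L$ be very ample on $X$. We may compute $L(u)$ with all the sections of the pull-back of $L$ to $\widehat X$. These are the polynomials of a fixed $\widehat T$-weight. So $L(u)$ is the minimum of $\sum n_\chi u(\chi)$ over the multidegrees $(n_\chi)$ having this weight. Passing to limits gives (2).

For (3), let $y\in V^\circ$ be fixed by $h$. Take general $c_1,\dots,c_d\in\cc$ and a positive cocharacter $\xi$ of $\widehat T$. Consider the multivalued map
\[
G(s,t)=\xi(s)y+(c_1t^{a_1},\dots,c_dt^{a_d}).
\]
Its branches are permuted by $h$. For small $s\neq0$, it takes values in $V^\circ$. This is clear for $t=0$, and for $t\neq0$ at most one coordinate vanishes.

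The sections of a very ample $L$ on $X$ are semi-invariants of a single character of $\widehat H$. One of them is non-zero at $y$, so all of them are $h$-invariant. Hence their compositions with $G$ are polynomials in $(s,t)$. They define a meromorphic map $(\cc^2,0)\dashrightarrow X$ which is holomorphic for $s\neq0$. The proof of Lemma~\ref{lem:cycle} applies to this map. It gives cycles of rational curves $\Gamma$ and $\Gamma'$ on $X$, with the same support, such that
\[
L\cdot\Gamma=L(u^h)\qquad\text{and}\qquad L\cdot\Gamma'=L\cdot\xi
\]
for every $L$. The first equality bounds the degrees of the components independently of $\xi$. So, if we choose $\xi$ outside finitely many proper subspaces, the second equality shows that they span $N_1(X)$. Hence $N(u^h)=N\cdot\Gamma\geq\|N\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
The inequality is part of Proposition~\ref{prop:finite}. We prove that the pair is toric in two steps.\\

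\noindent\textit{Step 1:} We show that $\widehat H$ is abelian.

Suppose that $g=g_1g_2g_1^{-1}g_2^{-1}\neq1$ for some $g_1,g_2\in\widehat H$. Then $g$ acts trivially on $Y$ and has determinant one. It moves at least two coordinates, so the weights of $u:=\bar u^g$ add up to at most $d-1$.

The valuations $u^g$ and $u^{g^{-1}}$ take integer values on $g$-invariant functions. So their values on $f_k$ and $M_j$ are integers, which are positive by Lemma~\ref{lem:positive}. By Lemma~\ref{lem:monomial}(1), we get $u(f_k)\geq1$ and $M_j(u)\geq1$.

The semisimple element $g_1$ and the torus $\widehat T$ lie in a common maximal torus of $\mathrm{GL}(V)$. This maximal torus has a fixed point on the projective variety $\widehat X$. Hence some $h\in g_1\widehat T$ fixes a point of $V^\circ$.

If $g$ acts non-trivially on $V_\chi$, then $g_1$ is not a scalar on $V_\chi$, so $h$ acts non-trivially on it. It follows that
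\[
u(\chi)\geq\tfrac12\big(u^h(\chi)+u^{h^{-1}}(\chi)\big)
\]
for every $\chi$. By Lemma~\ref{lem:monomial}(2) and (3), we obtain $N(u)\geq\|N\|$. Now~\eqref{eq:monomial} gives $\kappa\leq\Phi(u)\leq d-1$, which is a contradiction.\\

\noindent\textit{Step 2:} We choose coordinates adapted to $\lfloor B\rfloor$.

Let $f_1,\dots,f_r$ be the equations of the components of $\lfloor B\rfloor$, viewed as polynomials on $V$. Suppose that their linear parts span a space of dimension $r'<r$. Choose coordinates such that the first $r'$ span this space. Let $u$ have weight $2$ on these coordinates and weight $1$ on the others. Then $u(f_k)\geq2$ for $k\leq r$. By Lemma~\ref{lem:monomial}(2), and (3) with $h=1$, we have $N(u)\geq\|N\|$. Lemma~\ref{lem:positive} and~\eqref{eq:monomial} give $\kappa+r\leq d+r'$. This contradicts $\kappa>d-1$.

Thus the linear parts of $f_1,\dots,f_r$ are independent. By Step 1, the group $\widehat H$ is diagonalizable. So we can complete $f_1,\dots,f_r$ to $d$ semi-invariants whose linear parts form a basis. They are homogeneous for a positive grading, so they generate $\cO(V)$. The torus $(\cc^*)^d$ that scales these generators contains $\widehat H$ and preserves $V^\circ$. It acts on $X$ with a dense orbit and preserves $\lfloor B\rfloor$.
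\end{proof}

\section{Mukai type statements}

We now deduce the two corollaries of the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:sum}]
We have $\|-(K_X+B)\|\geq\iota\rho(X)$. Apply Theorem~\ref{thm:main} with $\bM=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
Assume that $\kappa=\|-K_X\|>d-1$. We keep the notation of Subsection~\ref{subsec:toric}, so $X=V^\circ/\widehat H$ is toric.

Suppose that some $h\neq1$ fixes a point of $V^\circ$. The action is free over $Y^+$, so $h$ moves at least two coordinates. By Lemma~\ref{lem:monomial} and~\eqref{eq:monomial}, we get $\kappa\leq N(\bar u^h)\leq d-1$, which is a contradiction. Hence the action is free and $X$ is smooth. In particular, $\kappa$ is an integer, so $\kappa=d$.

Denote by $v$ the primitive generators of the $d$ rays of the fan, and by $D_v$ the invariant divisors. For a maximal cone $\sigma$, let $(C_{\sigma,v})_{v\notin\sigma}$ be the basis of $N_1(X)$ dual to $(D_v)_{v\notin\sigma}$. Every nef class is a non-negative combination of these $D_v$. So the $C_{\sigma,v}$ are integral classes in the Mori cone. On a smooth projective toric variety, each such class is a sum of classes of rational curves~\cite{Cas03}.

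Let $l_\sigma$ be the linear form equal to $1$ on the generators of $\sigma$. Then $-K_X\cdot C_{\sigma,v}=1-l_\sigma(v)$, so
\[
d=\kappa\leq\sum_{v\notin\sigma}-K_X\cdot C_{\sigma,v}=d-l_\sigma\Big(\sum_vv\Big).
\]
Taking $\sigma$ to contain $\sum v$ shows that $\sum v=0$. So equality holds for every $\sigma$. It follows that no $C_{\sigma,v}$ is a sum of two or more classes of rational curves. Otherwise, more than $\rho$ curves of total degree $d$ would span $N_1(X)$, and we could discard one of them.

Let $y$ be a generator of $\sigma$. Let $\sigma'$ be the adjacent maximal cone in which $y$ is replaced with some $w$. Then $D_y\cdot C_{\sigma,w}=1$, and for $v\notin\sigma$ different from $w$ we have
\[
C_{\sigma',v}=C_{\sigma,v}-(D_y\cdot C_{\sigma,v})\,C_{\sigma,w}.
\]
Neither $C_{\sigma,v}$ nor $C_{\sigma',v}$ decomposes, so $D_y\cdot C_{\sigma,v}=0$. Thus the generators of $\sigma$ are partitioned into subsets indexed by the $v\notin\sigma$, and each $v$ is minus the sum of its subset. These are the rays of a product of projective spaces. The fan of a toric Fano variety is determined by its rays, so we are done.
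\end{proof}

\section{Examples and Questions}

The first examples show that Theorem~\ref{thm:main} is sharp, and that its terms can be combined in the equality case.

\begin{example}
A smooth quadric $X$ of dimension $n\geq3$ has $\|-K_X\|=n$. Its numerical complexity is $1$, and it is not toric. Likewise, if $B\subset\pp^n$ is a smooth quadric and $n\geq2$, then $\cnum(\pp^n,B)=1$ and the pair is not toric.
\end{example}

\begin{example}
Let $X$ be a Hirzebruch surface, let $B$ be its negative section, and let $N=-(K_X+B)$. A fiber has $N$-degree $1$, the curve $B$ has $N$-degree $2$, and every horizontal curve has $N$-degree at least $2$. So $|B|+\|N\|=1+3$, and $\cnum(X,B)=0$.
\end{example}

The numerical complexity can be much smaller than the generalized complexity.

\begin{example}
Let $X$ be a del Pezzo surface of degree $1$. Intersecting with $-K_X$ shows that $|B|+|\bM|\leq1$ for every generalized log Calabi--Yau structure on $X$. So $\dim X+\rho(X)-|B|-|\bM|\geq10$. On the other hand, the $(-1)$-curves span $N_1(X)$. Hence $\|-K_X\|=9$ and $\cnum(X)=2$.
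\end{example}

\begin{example}
The Picard rank cannot be used without a hypothesis such as $\qq$-factoriality. The quadric cone over $\pp^1\times\pp^1$ has dimension $3$, Picard rank $1$, and five invariant divisors. For an arbitrary variety of Fano type, Theorem~\ref{thm:main} holds if the term $\rho(X)$ in $\cnum$ is replaced with the rank of $\Cl(X)$. Indeed, passing to a small $\qq$-factorialization does not decrease $\|N\|$.
\end{example}

We close with two questions. The Fano type hypothesis enters through the finite generation and the klt property of the Cox ring. In particular, it is used in~\eqref{eq:arcs} to bound the degrees of curves.

\begin{question}
Does Theorem~\ref{thm:main} hold for every $\qq$-factorial projective variety such that $N_1(X)$ is spanned by rational curves?
\end{question}

Fano varieties of nef complexity less than two are classified in~\cite{Wat26}. Smooth Fano varieties that miss equality in Theorem~\ref{thm:Mukai} by one are classified in~\cite{Li26}.

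\begin{question}
If $1\leq\cnum(X,B,\bM)<2$, does $X$ carry a log Calabi--Yau pair of complexity less than two?
\end{question}

\end{document}
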